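\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{mdef}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\lsa}{\lessapprox}
\newcommand{\jbr}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bxi}{\boldsymbol{\xi}}

\title[Global well-posedness for generalised KP II equations]
{Global well-posedness below $L^2$ for the dispersion generalised
Kadomtsev-Petviashvili II equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

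\begin{document}

\begin{abstract}
We prove that the equation
$(u_t-|D_x|^\al u_x+(u^2)_x)_x+u_{yy}=0$, $\frac43<\al\le6$, is globally
well-posed for real valued data of any size in $H^{s_1,s_2}(\R^2)$ whenever
$s_1>\max(1-\frac34\al,\frac14-\frac38\al)$ and $s_2\ge0$. This is the whole
range of Hadac's local theorem. It contains all subcritical $s_1$ if $\al\le2$,
and all $s_1>-\frac54$ for the fifth order KP II equation. For every such
$s_1$, negative or positive, the $H^{s_1,0}$-norm of the solution grows more
slowly than any power of time. The proof does not use complete integrability.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long time behaviour of real valued solutions of the
dispersion generalised Kadomtsev-Petviashvili II equation
\begin{equation}\label{eq:kp}
 (u_t-|D_x|^\al u_x+(u^2)_x)_x+u_{yy}=0\quad\text{in }\R^3,\qquad u(0)=u_0,
\end{equation}
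with $\frac43<\al\le6$. For $\al=2$ this is the KP II equation \cite{KP}, and for
$\al=4$ it is the fifth order KP II equation. The data are taken from the space
$H^{s_1,s_2}(\R^2)$ with norm
$\|\jbr{\xi}^{s_1}\jbr{\eta}^{s_2}\widehat{u_0}\|_{L^2}$.

Bourgain \cite{Bo93} solved the KP II equation in $L^2$. His local result was
extended to $s_1>-\frac13$ in \cite{TT,IM01}, and the fifth order equation was
solved locally for $s_1>-\frac54$ in \cite{ILM}. Hadac \cite{Ha} proved that
\eqref{eq:kp} is locally well-posed for $s_2\ge0$ and
\[
 s_1>s_\al:=\max\big(1-\tfrac34\al,\ \tfrac14-\tfrac38\al\big).
\]
If $\al\le2$, then $s_\al$ is the scaling exponent $1-\frac34\al$. For $\al=2$
the endpoint was reached by Hadac, Herr and Koch \cite{HHK}, who also proved
global existence and scattering for small data in $\dot H^{-\frac12,0}$.

For large data the global theory has stayed far behind. The quadratic part of
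the Hamiltonian is indefinite, and conservation of the $L^2$-norm gives global
solutions only for $s_1\ge0$, see \cite[Theorem 1.6]{Ha}. Negative exponents
have been treated by Bourgain's frequency splitting \cite{Bo98} and by the
$I$-method \cite{CKSTT}. For $\al=2$, after \cite{Tz,IM01}, Isaza and Mej\'ia
\cite{IM03} reached $s_1>-\frac1{14}$. For $\al=4$, Isaza, L\'opez and Mej\'ia
\cite{ILM} reached $s_1>-\frac47$, and Yan, Li and Zhang \cite{YLZ} obtained
$s_1>-\frac{(3\al-4)^2}{28\al}$ for $\al\ge4$. Polynomial bounds for higher
Sobolev norms of solutions of KP II are proved in \cite{IMT}. Recently Chen
\cite{Ch} proved scattering for large localised $L^2$ data by inverse
scattering, a method which is specific to $\al=2$.

We close the gap between the local and the global range. For the two classical
equations the result is as follows.

\begin{theorem}\label{th:classical}
Let $s_2\ge0$. For real valued data in $H^{s_1,s_2}(\R^2)$, the KP II equation is
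globally well-posed if $s_1>-\frac12$, and the fifth order KP II equation is
globally well-posed if $s_1>-\frac54$.
\end{theorem}

This is a special case of our main theorem.

\begin{theorem}\label{th:main}
Let $\frac43<\al\le6$, $s_1>s_\al$ and $s_2\ge0$. For every real valued
$u_0\in H^{s_1,s_2}(\R^2)$ the solution $u$ of \eqref{eq:kp} exists for all
times. For every $T>0$ the map $u_0\mapsto u\in C([-T,T];H^{s_1,s_2}(\R^2))$ is
real analytic. Moreover, for all $R,\eps>0$ there is $C=C(\al,s_1,R,\eps)$ such
that $\|u_0\|_{H^{s_1,0}}\le R$ implies
\begin{equation}\label{eq:growth}
 \|u(t)\|_{H^{s_1,0}}\le C\jbr{t}^{\eps},\qquad t\in\R .
\end{equation}
\end{theorem}

Theorem~\ref{th:main} follows by scaling from a statement about small data.

\begin{theorem}\label{th:small}
Let $\frac43<\al\le6$ and $s>s_\al$. There is $C>0$, and for every $A\ge1$ there
is $r_0>0$, with the following property. If $u_0$ is real valued and
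$\|u_0\|_{H^{s,0}}\le r\le r_0$, then the solution of \eqref{eq:kp} exists for
$|t|\le r^{-A}$ and satisfies $\|u(t)\|_{H^{s,0}}\le Cr$ for these $t$.
\end{theorem}

\begin{rem}
Solutions are understood as in \cite{Ha}. They solve the integral equation and
belong, locally in time, to the space $X$ of Section~\ref{se:spaces}. They are
unique in this class.
\end{rem}

\begin{rem}
The norm in Theorem~\ref{th:small} is inhomogeneous. The low frequencies of
$u_0$ may be arbitrarily large in the scale invariant norm, and their evolution
need not be close to a linear one. We use only a bound for their $L^2$-norm. We
do not prove scattering, nor \eqref{eq:growth} with $\eps=0$, and we do not
treat $s_1=s_\al$.
\end{rem}

\begin{rem}
In the $I$-method one adds up the errors made on unit time intervals, and this
limits the time to a fixed power of $r^{-1}$. We estimate the errors on the long
interval as a whole. Free waves lie in $L^2_tL^\infty_{xy}$ up to a logarithm.
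So a quadrilinear term with two high frequency factors can be integrated over a
very long time, even if its other two factors are only in
$L^\infty_tL^2_{xy}$.

A normal form produces such terms, but with divisors that are very small when one
frequency is very low. We therefore remove the quadratic interactions gradually,
by a flow. Higher frequencies are removed first, and among comparable
frequencies larger divisors are removed first. With this order the small
divisors occur only in a commutator, where they cancel
(Lemma~\ref{le:quartic}). The $L^2_tL^\infty_{xy}$ bound for the solution is then
obtained by induction on the length of the time interval.

Several ingredients come from earlier work. Strichartz estimates for the high
frequencies on long intervals were introduced by Dodson \cite{Do12}, who combined
them with the $I$-method for Schr\"odinger equations in \cite{Do19}. For normal
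forms see Shatah \cite{Sh}, and for their construction by a flow see Hunter and
Ifrim \cite{HI}. Removing interactions in the order of decreasing divisors is the
principle of the flow equations of G{\l}azek and Wilson \cite{GW} and of Wegner
\cite{We}. Our use of the quadratic variation follows \cite{HHK}.
\end{rem}

We use the following notation.
\begin{itemize}
\item A spatial frequency is $k=(\xi,\eta)$, and $\sigma=\eta/\xi$ is its slope.
We put $\phi(\xi)=\xi|\xi|^\al$ and $\omega(k)=\phi(\xi)-\eta^2/\xi$. The free
group $U(t)$ has the multiplier $e^{it\omega}$, and
$\cL u=U(t)\partial_t(U(-t)u)$. Thus \eqref{eq:kp} reads
$\cL u+\partial_x(u^2)=0$.
\item $m$ is smooth, even and nondecreasing on $[0,\infty)$, with $m(\xi)=1$ for
$|\xi|\le1$ and $m(\xi)=|\xi|$ for $|\xi|\ge2$. On $H^s:=H^{s,0}(\R^2)$ we use
the equivalent norm $\|f\|_s=\|m(\xi)^s\widehat f\|_{L^2}$. The pairing is
$\jbr{f,g}=\int fg\,dx\,dy$.
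\item $\chi\in C_0^\infty((-2,2);[0,1])$ is even and equals $1$ on $[-1,1]$. For
$N\in2^\Z$ the operator $P_N$ has the multiplier $\chi(\xi/N)-\chi(2\xi/N)$. A
function \emph{has frequency $N$} if its Fourier transform is supported in
$N/2\le|\xi|\le2N$.
\item \emph{Bump functions} have supports in a fixed ball and uniformly bounded
derivatives of each order. Their inverse Fourier transforms are uniformly bounded
in $L^1$, and a linear change of variables preserves this bound.
\end{itemize}
From now on $\al\in(\frac43,6]$ and $s>s_\al$ are fixed, so that
\begin{equation}\label{eq:s}
 1-\tfrac34\al<\min(s,0),\qquad 2s>\tfrac12-\tfrac34\al .
\end{equation}

\section{The solution spaces and a truncated equation}\label{se:spaces}

For a function $c$ on $\{k_1+k_2+k_3=0\}$ let $\Pi_c$ be the bilinear operator
\[
 \widehat{\Pi_c(f_1,f_2)}(-k_3)=\frac1{2\pi}\int c(k_1,k_2,k_3)\,
 \widehat{f_1}(k_1)\widehat{f_2}(k_2)\,dk_1 ,
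\]
so that $\Pi_1(f_1,f_2)=f_1f_2$. If $c$ is symmetric, then so is the form
$\jbr{\Pi_c(f_1,f_2),f_3}$. The resonance function is
\[
 \Omega=\sum_{j=1}^3\omega(k_j)
 =\sum_{j=1}^3\phi(\xi_j)+\frac{\xi_1\xi_2}{\xi_3}(\sigma_1-\sigma_2)^2 .
\]
It is symmetric, odd and invariant under the shears
$\eta_j\mapsto\eta_j-\sigma_0\xi_j$. Both terms on the right have the sign of
$\xi_1\xi_2\xi_3$, and the first has size $|\xi_{\min}||\xi_{\max}|^\al$ by
\cite[Lemma 3.4]{Ha}. Here $|\xi_{\min}|$ and $|\xi_{\max}|$ are the smallest and
the largest of the $|\xi_j|$. Hence
\begin{equation}\label{eq:res}
 |\Omega|\gs|\xi_{\min}|\big(|\xi_{\max}|^\al+|\sigma_i-\sigma_j|^2\big),
 \qquad 1\le i,j\le3 .
\end{equation}

\begin{lemma}\label{le:CS}
Let $|c|\ls1$, and let $c$ be supported where $|\xi_j|\sim N_j$ and
$|\Omega|\ls M$. Put $K=\min N_j$ and $N=\max N_j$. Then $c=0$ unless
$KN^\al\ls M$, and in this case
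\[
 \|\Pi_c\|_{L^2\times L^2\to L^2}\ls M^{\frac14}K^{\frac34}\ls MN^{-\frac34\al}.
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:res}. By duality we may assume $N_1=K$.
For fixed $k_2$, \eqref{eq:res} confines $k_1$ to a set of area
$\ls K^2(M/K)^{1/2}$. Apply the Cauchy-Schwarz inequality to
$\jbr{\Pi_c(f_1,f_2),f_3}$, first in $k_1$ and then in $k_2$.
\end{proof}

We recall what we need from \cite{Ha}. Let $\lambda=\tau-\omega(k)$, where $\tau$
is dual to $t$, and let $\cI F=\chi(t)\int_0^tU(t-t')F(t')\,dt'$. For a space $E$
of functions on $\R^3$ let $E^\delta$ have the norm
$\|\mathcal F^{-1}(\jbr{\lambda}^\delta\widehat u)\|_E$.

\begin{prop}[Hadac]\label{pr:Hadac}
There are Banach spaces $X\hookrightarrow C_b(\R;H^s)\cap L^2(\R;H^s)$ and
$\tilde X\hookleftarrow L^2(\R;H^s)$, whose norms are equivalent to weighted
$L^2$-norms of the space-time Fourier transform, such that
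\begin{equation}\label{eq:Hbil}
 \|\partial_x(u_1u_2)\|_{\tilde X}\ls\|u_1\|_X\|u_2\|_X .
\end{equation}
For some $\delta>0$ one also has
\begin{equation}\label{eq:Hlin}
 \|\chi(t)U(t)f\|_{X^\delta}\ls\|f\|_s,\quad
 \|\cI F\|_{X^\delta}\ls\|F\|_{\tilde X},\quad
 \|\cI F\|_{X}\ls\|F\|_{\tilde X^{-\delta}} .
\end{equation}
\end{prop}

\begin{proof}
The spaces and \eqref{eq:Hbil} are those of \cite[Theorem 4.1]{Ha}. They are
formed by sums and intersections from three pairs of Bourgain spaces. In each pair
the exponents $b,b'$ of $\jbr\lambda$ satisfy $-\frac12<b'\le0\le b<b'+1$.
So \cite[Propositions 2.5 and 2.6]{Ha} still apply after $b$ is increased, or
$b'$ is decreased, by a small $\delta$. This gives \eqref{eq:Hlin}.
\end{proof}

For a large parameter $\Sigma$ we define the truncated symbol
\[
 a=\chi(\Omega/\Sigma)\prod_{j=1}^3\big(1-\chi(\Sigma\xi_j)\big).
\]
It is real, even and symmetric. By \eqref{eq:res}, on its support
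\begin{equation}\label{eq:range}
 \Sigma^{-1}\le|\xi_j|\ls\Sigma^{\frac32},\qquad
 \Sigma^{-\al-1}\ls|\Omega|\le2\Sigma .
\end{equation}
By Lemma~\ref{le:CS}, $\partial_x\Pi_c$ is a bounded bilinear map on $H^s$ for
every bounded $c$ supported there. Also,
\begin{equation}\label{eq:interaction}
 U(-t)\Pi_c(U(t)f_1,U(t)f_2)=\Pi_{e^{it\Omega}c}(f_1,f_2).
\end{equation}
Hence the truncated equation
\begin{equation}\label{eq:trunc}
 \cL w+\partial_x\Pi_a(w,w)=0
\end{equation}
is a smooth ordinary differential equation in $H^s$ for $U(-t)w$. We denote its
flow by $\Phi_\Sigma(t)$, and the flow of \eqref{eq:kp} by $\Phi(t)$.

\begin{lemma}\label{le:approx}
There are $r_1,c_0>0$ such that both flows are defined for $\|f\|_s<r_1$ and
$|t|\le1$. For these $f$ and $t$, uniformly in $\Sigma$,
\begin{gather*}
 \|\Phi(t)f\|_s+\|\Phi_\Sigma(t)f\|_s\ls\|f\|_s,\qquad
 \|d\Phi_\Sigma(t)(f)\|_{H^s\to H^s}\ls1,\\
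 \|\Phi(t)f-\Phi_\Sigma(t)f\|_s\ls\Sigma^{-c_0}.
\end{gather*}
\end{lemma}

\begin{proof}
The norms in \eqref{eq:Hbil} are weighted $L^2$-norms on the Fourier side. So
\eqref{eq:Hbil} also holds for $\partial_x\Pi_c$, uniformly in $|c|\le1$. For
small $f$ we solve
\[
 u=\chi(t)U(t)f-\cI\partial_x(u^2),\qquad
 w=\chi(t)U(t)f-\cI\partial_x\Pi_a(w,w)
\]
by contraction in $X^\delta$. This gives the first two bounds, and subtracting
the equations gives
$\|u-w\|_X\ls\|\partial_x\Pi_{1-a}(u,u)\|_{\tilde X^{-\delta}}$.

Let $1\le M\le\Sigma$, and write $1-a=c'+c''$ according to whether $|\Omega|>M$ or
$|\Omega|\le M$. In any interaction one of the three values of $|\lambda|$ is at
least $|\Omega|/3$. Therefore
\[
 \|\partial_x\Pi_{c'}(u,u)\|_{\tilde X^{-\delta}}\ls M^{-\delta}\|u\|_{X^\delta}^2 .
\]
The dyadic pieces of $c''$ have $K\ls\Sigma^{-1}$ and $KN^\al\ls M$. For
$0<\theta<\frac34$, Lemma~\ref{le:CS} bounds them on $L^2$ by
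$CMK^\theta m(N)^{-\al(3/4-\theta)}$. The derivative and the Sobolev weights
contribute a factor $\ls N$ if the output has frequency $\sim N$, and a factor
$\ls Km(N)^{-2s}$ otherwise. By \eqref{eq:s} we have $\max(1,-2s)<\frac34\al$. So
for small $\theta$ the dyadic sum converges, and
\[
 \|\partial_x\Pi_{c''}(u,u)\|_{L^2H^s}
 \ls M\Sigma^{-\theta}\|u\|_{L^\infty H^s}\|u\|_{L^2H^s}.
\]
Now take $M=\Sigma^{\theta/2}$.
\end{proof}

\section{Strichartz and bilinear estimates on sectors}\label{se:sectors}

Fix $\varphi\in C_0^\infty((-1,1))$ with $\sum_{j\in\Z}\varphi(\cdot-j)=1$. For
$W>0$ let $P_{W,j}$ have the multiplier $\varphi(\sigma/W-j)$. We write
$\tilde P_{W,j}$ for $\sum_{|i-j|\le C}P_{W,i}$ with a suitable constant $C$.
After a smooth cut-off to $|\xi|\sim N$, the multiplier of $P_{W,j}$ is a bump
function of $(\xi/N,(\eta-jW\xi)/(NW))$, and its support has area $\ls N^2W$. So
on functions of frequency $N$ the $P_{W,j}$ are uniformly bounded in every $L^p$,
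and
\begin{equation}\label{eq:Bern}
 \|P_{W,j}f\|_{L^\infty}\ls NW^{\frac12}\|P_{W,j}f\|_{L^2}.
\end{equation}

\begin{mdef}
For $f$ of frequency $N\le\Sigma^2$ let
\[
 \|f\|_{Z_N}=\max_W\Big(\sum_{j\in\Z}\|P_{W,j}f\|_{L^\infty}^2\Big)^{\frac12},
\]
where $W$ runs over the numbers $2^iN^{\al/2}\le\Sigma^\al$ with $i=0,1,\dots$.
Put $\gamma=\frac\al4-\frac12$. For $\nu>0$ let
\[
 \|f\|_{Y^{\pm s}_\nu}=\sum_{\nu\le N\le\Sigma^2}m(N)^{\pm s+\gamma}\|P_Nf\|_{Z_N}.
\]
\end{mdef}

Comparable widths $W$ give comparable sums. Thus $\|f\|_{Z_N}$ controls the sum
over $j$ whenever $N^{\al/2}\ls W\ls\Sigma$. Since $-\frac16<\gamma\le1$,
\eqref{eq:Bern} gives the crude bound
\begin{equation}\label{eq:crude}
 \|f\|_{Y^{\pm s}_\nu}\ls\Sigma^7\|f\|_{\pm s}.
\end{equation}

\begin{theorem}\label{th:Str}
Let $\Sigma^{-1}\le\nu\le1$, and let $J$ be an interval of length at most
$\Sigma$. Then
\[
 \|U(t)f\|_{L^2(J;Y_\nu^{\pm s})}\ls\nu^{-1}(\log\Sigma)^2\|f\|_{\pm s}.
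\]
\end{theorem}

\begin{proof}
The proof of \cite[Theorem 3.1]{Ha} establishes the decay estimate
\[
 \||D_x|^{2\gamma}U(t)f\|_{L^\infty}\ls|t|^{-1}\|f\|_{L^1}.
\]
Let $P$ be a real bump multiplier, in the variables above, which equals $1$ on the
support of the multiplier of $P_NP_{W,j}$. Then
\[
 \|U(t)P^2\|_{L^1\to L^\infty}\ls\min(N^2W,N^{-2\gamma}|t|^{-1}).
\]
The integral of the right hand side over $|t|\le\Sigma$ is
$\ls N^{-2\gamma}\log\Sigma$. Young's inequality and the $TT^*$ argument give
\[
 \|U(t)P_NP_{W,j}f\|_{L^2(J;L^\infty)}
 \ls N^{-\gamma}(\log\Sigma)^{\frac12}\|P_NP_{W,j}f\|_{L^2}.
\]
We square this and sum over $j$. There are $O(\log\Sigma)$ values of $W$ and of
$N$, and $(m(N)/N)^\gamma\ls\nu^{-1}$. The claim follows.
\end{proof}

\begin{cor}\label{co:V2}
Let $\nu$ and $J=[t_0,t_*]$ be as in Theorem~\ref{th:Str}, and let
$h\in C(J;H^s)$. Suppose that $\sum_i\|h(t_{i+1})-h(t_i)\|_s^2\le V^2$ for all
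partitions of $J$. Then
\[
 \|U(t)h(t)\|_{L^2(J;Y^s_\nu)}\ls\nu^{-1}(\log\Sigma)^3\big(\|h(t_0)\|_s+V\big).
\]
\end{cor}

\begin{proof}
Divide $J$ into $2^l$ equal intervals. Let $h_l$ be the step function which on
each of them equals the value of $h$ at the left endpoint. The nonzero values of
$h_{l+1}-h_l$ are increments of $h$ over disjoint intervals. So
Theorem~\ref{th:Str}, applied on each step, gives
$\|U(t)(h_{l+1}-h_l)\|_{L^2(J;Y^s_\nu)}\ls\nu^{-1}(\log\Sigma)^2V$. The theorem
also applies to $h_0=h(t_0)$. Finally
$\|h-h_l\|_{L^2(J;H^s)}^2\le2^{-l}\Sigma V^2$. We stop at $2^l\sim\Sigma^{15}$ and
use \eqref{eq:crude} for $h-h_l$.
\end{proof}

We call $c$ a \emph{standard symbol of type $(N_1,N_2,N_3;M)$} if
$c=h(\xi_1,\xi_2,\xi_3,\Omega)$, where $h$ is supported in $|\xi_j|\sim N_j$ and
is a bump function of $(\xi_1/N_1,\xi_2/N_2,\xi_3/N_3,\Omega/M)$.

\begin{lemma}\label{le:bil}
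Let $c$ be such a symbol, with $M\ls\Sigma$ and $K=\min N_j\gs\Sigma^{-1}$. Put
$N=\max N_j$. If $f_1$ and $f_2$ have frequencies $N_1$ and $N_2$, then
\begin{align}
 \|\Pi_c(f_1,f_2)\|_{L^1}&\ls\|f_1\|_{L^2}\|f_2\|_{L^2},\label{eq:b1}\\
 \|\Pi_c(f_1,f_2)\|_{L^2}&\ls\|f_1\|_{Z_{N_1}}\|f_2\|_{L^2},\label{eq:b2}\\
 \|\Pi_c(f_1,f_2)\|_{L^\infty}&\ls\|f_1\|_{Z_{N_1}}\|f_2\|_{Z_{N_2}}.\label{eq:b3}
\end{align}
If in addition $N_1\sim N$, then
\begin{equation}\label{eq:b4}
 \|P_{N_3}\Pi_c(f_1,f_2)\|_{Z_{N_3}}
 \ls MN^{-\frac34\al}\|f_1\|_{Z_{N_1}}\|f_2\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $W=(M/K)^{1/2}$. We may assume $KN^\al\ls M$, so that
$N^{\al/2}\ls W\ls\Sigma$. Let $F_j=\Pi_c(P_{W,j}f_1,f_2)$. By \eqref{eq:res}, all
three slopes lie within $O(W)$ of $jW$ on the support of the symbol
$c\,\varphi(\sigma_1/W-j)$ of $F_j$. We claim that this symbol is a bump function
in suitable linear coordinates.

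A shear reduces the claim to $j=0$. As coordinates we take a frequency
$k=(\xi,\eta)$ whose dyadic size is $K$, and one other frequency
$p=(\xi',\eta')$. Then $|\xi'|\sim|\xi+\xi'|\sim N$ and
\begin{equation}\label{eq:Om}
 \Omega=\phi(\xi)+\phi(\xi')-\phi(\xi+\xi')
 -\frac{(\xi\eta'-\xi'\eta)^2}{\xi\xi'(\xi+\xi')} .
\end{equation}
Measure $k$ in the units $(K,KW)$ and $p$ in the units $(N,NW)$. The support is
then bounded. On it, the last term of \eqref{eq:Om} is $KW^2=M$ times a function
which is bounded together with all its derivatives. The sum of the first three
terms is $KN^\al\ls M$ times such a function. For $K\ll N$ this follows from
$\phi(\xi+\xi')-\phi(\xi')=\xi\int_0^1\phi'(\xi'+\theta\xi)\,d\theta$. The claim is
proved.

Thus $F_j$ is an integral of products of translates of $\tilde P_{W,j}f_1$ and
$\tilde P_{W,j}f_2$ against a measure of bounded mass. Hence
\begin{equation}\label{eq:Holder}
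 \|F_j\|_{L^q}\ls\|\tilde P_{W,j}f_1\|_{L^{q_1}}\|\tilde P_{W,j}f_2\|_{L^{q_2}},
 \qquad\tfrac1q=\tfrac1{q_1}+\tfrac1{q_2}\le1 .
\end{equation}
Summing over $j$ with the Cauchy-Schwarz inequality gives
\eqref{eq:b1}--\eqref{eq:b3}.

For \eqref{eq:b4} there are two cases. If $N_3\sim K$, the Fourier support of
$F_j$ has area $\ls K^2W$. Bernstein's inequality and orthogonality give
$\|P_{N_3}F_j\|_{Z_{N_3}}\ls KW^{1/2}\|F_j\|_{L^2}$, and we use \eqref{eq:Holder}
with $(q_1,q_2)=(\infty,2)$. Otherwise $N_3\sim N$ and $N_2\sim K$. Then the
Fourier support of $F_j$ meets $O(WN^{-\al/2})$ sectors of each admissible width,
so $\|P_{N_3}F_j\|_{Z_{N_3}}\ls W^{1/2}N^{-\al/4}\|F_j\|_{L^\infty}$. We use
\eqref{eq:Holder} with $q_1=q_2=\infty$, and \eqref{eq:Bern} for $f_2$. In both
cases
\[
 \|P_{N_3}F_j\|_{Z_{N_3}}\ls KWN^{-\frac\al4}
 \|\tilde P_{W,j}f_1\|_{L^\infty}\|\tilde P_{W,j}f_2\|_{L^2}.
\]
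Since $KW=M/W\ls MN^{-\al/2}$, summing over $j$ gives \eqref{eq:b4}.
\end{proof}

\section{The main multilinear estimates}\label{se:main}

Fix an integer $n\ge1$ and a number $\kappa\ge4n(\al+2)$. Put
\[
 D=\Sigma^{(\al+2)/\kappa},\qquad\text{and let}\quad D^{-4n}\le\nu\le D^{-4}.
\]
From now on implicit constants may depend on $\al,s,n,\kappa$, and $\Sigma$ is
large in terms of these parameters. We write $F\lsa G$ if $F\ls D^CG$ with an
exponent $C=C(\al,s,n)$ which is \emph{independent of $\kappa$}. In particular
$\log\Sigma\lsa1$ and $\nu^{-1}\lsa1$.

Let $|\bxi|=(\xi_1^2+\xi_2^2+\xi_3^2)^{1/2}$. For $L>0$ define
\[
 a_L=a\,\chi\big(\Omega\,(|\bxi|/L)^\kappa\big),\qquad
 b_L=\frac{i}{\Omega}\,L\partial_La_L .
\]
The symbol $a_L$ describes the interactions that remain when the normal form has
reached the frequency $L$, and $b_L$ generates the normal form. Both symbols are
symmetric, and $\Pi_{a_L}$ and $\Pi_{b_L}$ preserve real valued functions. By
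\eqref{eq:range} we have $a_{\Sigma^3}=a$ and
\begin{equation}\label{eq:supp}
 |\bxi|\le DL\ \text{ on }\operatorname{supp}a_L,\qquad
 L/D\le|\bxi|\le DL\ \text{ on }\operatorname{supp}b_L .
\end{equation}
Localise smoothly to $|\xi_j|\sim N_j$, and put $N=\max N_j$ and
$M(N)=(L/N)^\kappa$. Then $a_L$ becomes a standard symbol with
$M=\min(\Sigma,M(N))$. On the support of $b_L$ we have $|\Omega|\sim M(N)$. So
$b_L$ vanishes unless $M(N)\ls\Sigma$, and $M(N)b_L$ becomes a standard symbol
with $M=M(N)$. By \eqref{eq:range}, each dyadic sum below has $\lsa1$ terms.

Define
\[
 q(f_1,f_2;f_3,f_4)=\jbr{\Pi_{b_L}(f_1,f_2),\partial_x\Pi_{a_L}(f_3,f_4)} .
\]
Let $Q_L(f_1,f_2,f_3,f_4)$ be the sum of the six terms $q$ obtained by choosing
which two of the four functions enter $\Pi_{b_L}$. It is a symmetric form.

\begin{theorem}\label{th:multi}
Let $D^2\nu\le L\le\Sigma^3$. Write $Y=Y^s_\nu$ and $Y'_L=Y^{-s}_{L/D^2}$. Then
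\begin{align}
 \|\partial_x\Pi_{b_L}(f,h)\|_s&\lsa\|f\|_s\|h\|_s,\label{eq:m1}\\
 \|\partial_x\Pi_{b_L}(f,f)\|_Y&\lsa\|f\|_s\|f\|_Y,\label{eq:m2}\\
 \|\Pi_{b_L}(f,g_x)\|_{Y'_L}&\lsa\|f\|_s\|g\|_{Y'_L}+\|f\|_Y\|g\|_{-s},\label{eq:m3}\\
 |Q_L(g_x,f,f,f)|&\lsa\|f\|_s\|f\|_Y
 \big(\|f\|_s\|g\|_{Y'_L}+\|f\|_Y\|g\|_{-s}\big).\label{eq:m4}
\end{align}
\end{theorem}

The main point is the next lemma, in which the two lowest frequencies cause no
loss.

\begin{lemma}\label{le:quartic}
Let $f_j$ have frequency $N_j$, where $N_1\ge N_2\ge N_3\ge N_4$. Then
$Q_L(f_1,\dots,f_4)$ vanishes unless $L/D\ls N_1\sim N_2\ls DL$, and
\begin{equation}\label{eq:quartic}
 |Q_L(f_1,\dots,f_4)|\lsa N_1^{-\al}\|f_1\|_{Z_{N_1}}\|f_2\|_{Z_{N_2}}
 \|f_3\|_{L^2}\|f_4\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:supp} and $\xi_1+\dots+\xi_4=0$.

\emph{Step 1: terms that need no cancellation.} In each of the six terms $q$ we
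decompose the common output frequency of $\Pi_{b_L}$ and $\Pi_{a_L}$ dyadically.
We call it the inner frequency and denote its size by $N_0$. Let $N$ be the
largest of the three dyadic frequencies in $b_L$. Then $N\gs L/D$, so
$N_1\lsa N$. If $f_1$ and $f_2$ enter the same operator, we apply \eqref{eq:b3}
to it and \eqref{eq:b1} to the other one. If not, we apply \eqref{eq:b2} to both.
In either case the piece is bounded by $CN_0/M(N)$ times the product of the norms
in \eqref{eq:quartic}. This suffices unless
\begin{equation}\label{eq:bad}
 N_0>C_1M(N)N^{-\al},
\end{equation}
where $C_1$ is a large constant.

Suppose that a nonzero piece satisfies \eqref{eq:bad}. By \eqref{eq:res} the
lowest frequency in $b_L$ is $\ls M(N)N^{-\al}\ll N_0$. So it is not the inner
frequency, and $N_0\sim N$. The largest frequency in $a_L$ is at least $N_0$.
Hence $|\Omega|\ls M(N)$ holds in $a_L$ as well, and the lowest frequency in $a_L$
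is also $\ls M(N)N^{-\al}$. Consequently each operator has one input of frequency
$\sim N_0$ and one of much lower frequency. So $f_1$ and $f_2$ enter different
operators, and with $M=M(N_1)$ we have
\begin{equation}\label{eq:star}
 M\ls\Sigma,\qquad \vartheta:=MN_1^{-\al-1}\ls C_1^{-1},\qquad
 N_3\ls\vartheta N_1 .
\end{equation}
It remains to estimate, assuming \eqref{eq:star}, the sum of the four terms in
which $f_1$ and $f_2$ enter different operators. We no longer decompose the inner
frequency.

\emph{Step 2: the commutator.} We treat
$q(f_1,f_3;f_2,f_4)+q(f_2,f_3;f_1,f_4)$. The other two terms are obtained by
exchanging $f_3$ and $f_4$, whose order plays no role here. Write $a_L[p,k]$ for
$a_L(p,k,-p-k)$, and similarly for $b_L$. By the symmetry of $a_L$ and $b_L$, the
symbol of our sum on $k_1+\dots+k_4=0$ is
\begin{equation}\label{eq:comm}
 i(\xi_1+\xi_4)\,b_L[k_1+k_4,k_3]\,a_L[k_1,k_4]
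 -i(\xi_1+\xi_3)\,b_L[k_1,k_3]\,a_L[k_1+k_3,k_4].
\end{equation}
Let $W=N_1^{\al/2}$ and replace $f_1$ by $P_{W,j}f_1$. After a shear we have
$j=0$. For $l=3,4$ put $W_l=(M/N_l)^{1/2}$. By \eqref{eq:star},
\begin{equation}\label{eq:boxes}
 W_l\gs W,\qquad N_l\ls\vartheta N_1,\qquad N_lW_l\ls\vartheta N_1W .
\end{equation}
On the support of the second product in \eqref{eq:comm}, the factor $b_L[k_1,k_3]$
and \eqref{eq:res} give $|\sigma_3|\ls W_3$. By \eqref{eq:boxes} the slope of
$k_1+k_3$ is then $O(W)$, and the last factor gives $|\sigma_4|\ls W_4$. The same
bounds hold for the first product. They imply $|\sigma_2|\ls W$, so we may replace
$f_2$ by $\tilde P_{W,j}f_2$.

Measure $k_1$ in the units $(N_1,N_1W)$ and $k_l$ in the units $(N_l,N_lW_l)$.
Since $W\ls W_l$, the discussion of \eqref{eq:Om} shows that $Mb_L[k_1,k_3]$ and
$a_L[k_1,k_4]$ are bounded, together with all their derivatives, in these units.
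This holds on every bounded set on which $|\xi_1|\sim N_1$ and $|\xi_l|\sim N_l$.
By \eqref{eq:boxes}, adding $k_3$ or $k_4$ to $k_1$ is a shift of size
$O(\vartheta)$ in the units of $k_1$. By the fundamental theorem of calculus, each
of the two products in \eqref{eq:comm} therefore differs from
$i\xi_1b_L[k_1,k_3]\,a_L[k_1,k_4]$ by
\[
 \frac{N_1}{M}\,\vartheta=N_1^{-\al}
\]
times a function which is bounded together with all its derivatives. The main
terms cancel. After multiplication by $\varphi(\sigma_1/W)$ and by smooth cut-offs
to $|\xi_l|\sim N_l$, $l=1,3,4$, the symbol \eqref{eq:comm} is thus $N_1^{-\al}$
times a bump function of $(k_1,k_3,k_4)$. As in \eqref{eq:Holder}, the
contribution of $P_{W,j}f_1$ is
\[
 \ls N_1^{-\al}\|\tilde P_{W,j}f_1\|_{L^\infty}\|\tilde P_{W,j}f_2\|_{L^\infty}
 \|f_3\|_{L^2}\|f_4\|_{L^2}.
\]
The Cauchy-Schwarz inequality in $j$ completes the proof.
\end{proof}

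\begin{proof}[Proof of Theorem~\ref{th:multi}]
It suffices to estimate single dyadic pieces. Let $N$ be the largest frequency of
a piece, and write $\bar N=m(N)$ and $\bar N_j=m(N_j)$. The two largest
frequencies are $\gs L/D$, hence at least $L/D^2\ge\nu$. So they are controlled by
the norms of $Y$ and $Y'_L$, and $\bar N\lsa N$.

Consider \eqref{eq:m1}, with input frequencies $N_1,N_2$ and output frequency
$N_3$. By Lemma~\ref{le:CS} we must bound
\[
 \Xi=\bar N_3^{1+s}\,\bar N_1^{-s}\,\bar N_2^{-s}\,\bar N^{-\frac34\al}.
\]
If $N_3\sim N$, then $\Xi\ls\bar N^{1-\frac34\al}\max(1,\bar N^{-s})$. Otherwise
$N_1\sim N_2\sim N$ and $\Xi\ls\bar N^{-\frac34\al-2s}\max(1,\bar N^{1+s})$. In
both cases $\Xi\ls1$ by \eqref{eq:s}.

For \eqref{eq:m2} we use \eqref{eq:b4}, with the input of higher frequency in
$Z$. The factor to be bounded is now $\Xi\,(\bar N_3/\bar N)^\gamma$. Only the
case $N_3\ll N$ is new. There the factor is
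\[
 \sim\bar N_3^{1+s+\gamma}\bar N^{-\frac34\al-2s-\gamma}
 \le\max\big(\bar N^{\frac12-\al-2s},\bar N^{1-\frac34\al-s}\big)\le1 .
\]

In \eqref{eq:m3} let $f$, the output and $g$ have frequencies $N_1$, $N_2$ and
$N_3$. Again we use \eqref{eq:b4} with the input of higher frequency in $Z$, and
we get the factor $\Xi\,(\bar N_2/\bar N)^\gamma$. Only outputs with
$N_2\ge L/D^2$ contribute, while $N\ls DL$. So this factor is $\lsa1$.

For \eqref{eq:m4} we use Lemma~\ref{le:quartic} and
$-\al-2\gamma=1-\frac32\al$. If $g$ carries one of the two largest frequencies,
the factor to be bounded is at most a constant times
$\bar N^{2-\frac32\al}\max(1,\bar N^{-2s})\le1$. If not, it is at most a constant
times
\[
 \bar N^{1-\frac32\al-2s}\max(1,\bar N^{1+s})\max(1,\bar N^{-s}).
\]
The total exponent is $2-\frac32\al-s$ for $s\ge0$, it is $2-\frac32\al-2s$ for
$-1\le s\le0$, and it is $1-\frac32\al-3s$ for $s\le-1$. Each is negative by
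\eqref{eq:s}. For the last one, add the two lower bounds for $s$ and $2s$.
\end{proof}

\section{Proof of Theorems~\ref{th:main} and \ref{th:small}}\label{se:proofs}

We first prove an almost conservation law for approximate solutions of
\eqref{eq:trunc}.

\begin{prop}\label{pr:long}
For every integer $B\ge1$ there is $\rho_0>0$ with the following property. Let
$0<\rho\le\rho_0$, $\Sigma=\rho^{-B}$ and $0<T\le\Sigma$. Let $w:[0,T]\to H^s$ be
real valued, with $U(-t)w$ continuous and piecewise $C^1$. Suppose that
\[
 \cL w+\partial_x\Pi_a(w,w)=e,\qquad\sup_t\|w(t)\|_s\le\rho,\qquad
 \|e\|_{L^1([0,T];H^s)}\le\rho^3 .
\]
Then $\big|\|w(T)\|_s^2-\|w(0)\|_s^2\big|\le\rho^{5/2}$.
\end{prop}

In Section~\ref{se:main} we take $n=75B+1$. We have $D=\rho^{-B(\al+2)/\kappa}$,
and the exponents hidden in $\lsa$ do not depend on $\kappa$. So we can choose
first $\kappa$ large and then $\rho_0$ small, in such a way that each of the
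finitely many factors hidden in $\lsa$ below is at most $\rho^{-1/100}$.

\begin{lemma}\label{le:step}
Let $w$ be as in Proposition~\ref{pr:long} and $D^{-4n}\le\nu\le D^{-4}$. Let
$J\subset[0,T]$ be a closed interval with
$\|w\|_{L^2(J;Y^s_\nu)}\le\rho^{3/4}$. Then $\|w(t)\|_s^2$ varies by at most
$\rho^{5/2}$ on $J$, and
\[
 \|w\|_{L^2(J;Y^s_{D^4\nu})}\le\rho^{7/8}.
\]
\end{lemma}

\begin{proof}
Put $Y=Y^s_\nu$ and $L_0=D^2\nu$. A prime denotes $L\partial_L$. Note that
$\int_{L_0}^{\Sigma^3}dL/L\lsa1$.

\emph{Step 1: the normal form.} For each fixed $t$ we solve
\[
 w_L'=\partial_x\Pi_{b_L}(w_L,w_L),\qquad w_{\Sigma^3}=w(t),
\]
downwards in $L$. By \eqref{eq:m1} the solution exists for $L_0\le L\le\Sigma^3$,
and $\|w_L\|_s\le2\rho$. By \eqref{eq:m1}, \eqref{eq:m2} and Gronwall's
inequality,
\begin{equation}\label{eq:close}
 \|w_L-w\|_s\lsa\rho^2,\qquad\|w_L-w\|_Y\lsa\rho\|w\|_Y,\qquad
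 \|w_L\|_Y\le2\|w\|_Y .
\end{equation}
All these norms are finite by \eqref{eq:crude}. By \eqref{eq:interaction} and the
smooth dependence of solutions of ordinary differential equations on parameters,
$U(-t)w_L$ is continuous and piecewise $C^1$ in $t$, and $\cL$ commutes with
$L\partial_L$. Define
\[
 \cR_L=\cL w_L+\partial_x\Pi_{a_L}(w_L,w_L),
\]
so that $\cR_{\Sigma^3}=e$. By \eqref{eq:interaction},
\[
 \cL\Pi_{b_L}(w_L,w_L)=2\Pi_{b_L}(w_L,\cL w_L)+\Pi_{i\Omega b_L}(w_L,w_L).
\]
Since $i\Omega b_L=-a_L'$, the quadratic terms in $\cR_L'$ cancel, and
\begin{equation}\label{eq:R}
\begin{split}
 \cR_L'={}&2\partial_x\Pi_{b_L}(w_L,\cR_L)
 -2\partial_x\Pi_{b_L}\big(w_L,\partial_x\Pi_{a_L}(w_L,w_L)\big)\\
 &+2\partial_x\Pi_{a_L}\big(w_L,\partial_x\Pi_{b_L}(w_L,w_L)\big).
\end{split}
\end{equation}
Put $v=w_{L_0}$ and $\cR=\cR_{L_0}$. Then
\begin{equation}\label{eq:v}
 \cL v+\partial_x\Pi_{a_{L_0}}(v,v)=\cR .
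\end{equation}
By \eqref{eq:supp}, all frequencies in $a_{L_0}$ satisfy $|\xi_j|\le D^3\nu\le1$.

\emph{Step 2: the remainder.} Keep $t$ fixed, and let $g\in H^{-s}$ be real
valued. We solve the adjoint equation
\[
 g_L'=2\Pi_{b_L}(w_L,\partial_xg_L),\qquad g_{L_0}=g,
\]
upwards in $L$. The dual form of \eqref{eq:m1} gives $\|g_L\|_{-s}\le2\|g\|_{-s}$.
The norm of $Y'_L$ is nonincreasing in $L$, and $Y'_{L_0}=Y^{-s}_\nu$. Hence
\[
 \|g_L\|_{Y'_L}\le\|g\|_{Y^{-s}_\nu}
 +2\int_{L_0}^L\|\Pi_{b_\ell}(w_\ell,\partial_xg_\ell)\|_{Y'_\ell}\frac{d\ell}{\ell}.
\]
By \eqref{eq:m3}, \eqref{eq:close} and Gronwall's inequality we get
\[
 \|g_L\|_{Y'_L}\lsa\|g\|_{Y^{-s}_\nu}+\|w\|_Y\|g\|_{-s}.
\]
From \eqref{eq:R}, integration by parts and the symmetry of the symbols,
\begin{align*}
 \jbr{\cR_L,g_L}'&=2q(\partial_xg_L,w_L;w_L,w_L)+2q(w_L,w_L;\partial_xg_L,w_L)\\
 &=\tfrac23\,Q_L(\partial_xg_L,w_L,w_L,w_L).
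\end{align*}
We integrate in $L$ and use \eqref{eq:m4}. This gives
\[
 |\jbr{\cR,g}|\lsa\big(\|e\|_s+\rho\|w\|_Y^2\big)\|g\|_{-s}
 +\rho^2\|w\|_Y\|g\|_{Y^{-s}_\nu}.
\]
Now let $g$ depend on $t$. By the hypotheses on $e$ and $w$,
\begin{equation}\label{eq:key}
 \int_J|\jbr{\cR,g}|\,dt\lsa\rho^{\frac52}\|g\|_{L^\infty(J;H^{-s})}
 +\rho^{\frac{11}4}\|g\|_{L^2(J;Y^{-s}_\nu)}.
\end{equation}

\emph{Step 3: the $H^s$-norm.} We pair \eqref{eq:v} with $g=m(D_x)^{2s}v$. We have
$m=1$ on the frequencies of $a_{L_0}$. So the quadratic term contributes
$-\jbr{\Pi_{a_{L_0}}(v,v),v_x}$, which vanishes by symmetry since
$\xi_1+\xi_2+\xi_3=0$. Hence $\frac d{dt}\|v\|_s^2=2\jbr{\cR,g}$. Also
$\|g\|_{-s}\le2\rho$ and $\|g\|_{Y_\nu^{-s}}\ls\|v\|_Y\le2\|w\|_Y$. By
\eqref{eq:key}, $\|v\|_s^2$ varies by $\lsa\rho^{7/2}$ on $J$. By \eqref{eq:close}
we have $|\|v\|_s^2-\|w\|_s^2|\lsa\rho^3$. This proves the first claim.

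\emph{Step 4: the Strichartz norm.} Let $P$ be the sharp Fourier projection onto
$|\xi|\ge D^4\nu/2$, and let $h(t)=U(-t)Pv(t)$. As $P$ annihilates the quadratic
term in \eqref{eq:v}, we have $\partial_th=U(-t)P\cR$. Given a partition $(t_i)$
of $J$, put
\[
 d_i=h(t_{i+1})-h(t_i),\qquad V^2=\sum_i\|d_i\|_s^2,
\]
and let $g(t)=U(t)m(D_x)^{2s}d_i$ on $[t_i,t_{i+1})$. Then
$V^2=\int_J\jbr{\cR,g}\,dt$ and $\|g\|_{L^\infty(J;H^{-s})}\le V$. By
Theorem~\ref{th:Str}, $\|g\|_{L^2(J;Y^{-s}_\nu)}\lsa V$. So \eqref{eq:key} gives
$V\lsa\rho^{5/2}$, uniformly in the partition. The norm of $Y^s_{D^4\nu}$ depends
only on $Pv$. Corollary~\ref{co:V2} therefore gives
$\|v\|_{L^2(J;Y^s_{D^4\nu})}\lsa\rho$. By \eqref{eq:close} we have
$\|w-v\|_{L^2(J;Y)}\lsa\rho^{7/4}$. This proves the second claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:long}]
For $0\le i\le n-1$ put $\nu_i=D^{4(i-n)}$ and $T_i=\Sigma^{-14}\rho^{-i/5}$. We
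claim that
\[
 \|w\|_{L^2(J;Y^s_{\nu_i})}\le\rho^{3/4}
 \quad\text{for all intervals }J\subset[0,T]\text{ with }|J|\le T_i .
\]
For $i=0$ this follows from \eqref{eq:crude}. Suppose it holds for some $i<n-1$.
An interval of length at most $T_{i+1}$ is a union of at most $\rho^{-1/4}$
intervals of length at most $T_i$. By Lemma~\ref{le:step}, the norm of $w$ in
$L^2Y^s_{\nu_{i+1}}$ on this union is at most $\rho^{-1/8}\rho^{7/8}=\rho^{3/4}$.
This proves the claim. Since $T_{n-1}=\Sigma\ge T$, we may finally apply
Lemma~\ref{le:step} with $\nu=D^{-4}$ and $J=[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:small}]
We may use the equivalent norm $\|\cdot\|_s$. By the symmetry
$(t,x)\mapsto(-t,-x)$ it suffices to consider $t\ge0$. In view of
Lemma~\ref{le:approx} it is enough to show that $\|u(T)\|_s\le2r$ for all integers
$0\le T\le r^{-A}$. We argue by induction on $T$. Suppose that $\|u(j)\|_s\le2r$
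for $j=0,\dots,T-1$. Then $u$ exists on $[0,T]$ and $\|u(T)\|_s\ls r$.

Choose an integer $B\ge\max(A+1,(A+4)/c_0)$. Put $\rho=C_2r$ and
$\Sigma=\rho^{-B}$, where $C_2$ is a large constant. We join the points $u(j)$ by
an approximate solution of \eqref{eq:trunc}. For $j\le t\le j+1$ let
\[
 w(t)=\Phi_\Sigma(t-j)\big(u(j)+(t-j)z_j\big),\qquad
 z_j=\Phi_\Sigma(-1)u(j+1)-u(j).
\]
Then $w(j)=u(j)$ for $0\le j\le T$, and $U(-t)w$ is continuous and piecewise $C^1$.
Lemma~\ref{le:approx} gives $\|w(t)\|_s\ls r$ uniformly in $\Sigma$, so
$\|w(t)\|_s\le\rho$ if $C_2$ is large. It also gives
\[
 \|z_j\|_s\ls\|u(j+1)-\Phi_\Sigma(1)u(j)\|_s\ls\Sigma^{-c_0}.
\]
The error $e=\cL w+\partial_x\Pi_a(w,w)$ is the differential of $\Phi_\Sigma(t-j)$
applied to $z_j$. For small $r$ we therefore have $T\le\Sigma$ and
$\|e\|_{L^1H^s}\le Cr^{-A}\rho^{A+4}\le\rho^3$. Proposition~\ref{pr:long} yields
$\|u(T)\|_s^2\le r^2+\rho^{5/2}\le4r^2$, which closes the induction.
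\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
First let $s_2=0$ and $s=s_1$. For $0<\mu\le1$ the scaling
\[
 u_\mu(t,x,y)=\mu^\al u(\mu^{\al+1}t,\mu x,\mu^{1+\frac\al2}y)
\]
maps solutions to solutions. It preserves the class $X$, because for fixed $\mu$
it changes the weights only by bounded factors. Put
$\beta=\frac34\al-1+\min(s,0)$, which is positive by \eqref{eq:s}. Since
$\mu\,m(\xi)\ls m(\mu\xi)\le m(\xi)$, the corresponding scaling of functions on
$\R^2$ satisfies
\[
 \mu^{\beta+|s|}\|f\|_s\ls\|f_\mu\|_s\ls\mu^\beta\|f\|_s .
\]
Let $\|u_0\|_s\le R$. Choose $A\ge1$ with $\beta A\ge\al+2+(1+|s|)/\eps$. For
$\mu\le\mu_0(R,A)$ we apply Theorem~\ref{th:small} to $u_\mu$, with
$r=CR\mu^\beta$. After decreasing $\mu_0$ we have
$\mu^{\al+1}r^{-A}\ge\mu^{-(1+|s|)/\eps}$. Scaling back, we find that $u$ exists
and satisfies
\[
 \|u(t)\|_s\ls R\mu^{-|s|}\qquad\text{for }|t|\le\mu^{-(1+|s|)/\eps}.
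\]
Letting $\mu\to0$ shows that $u$ is global. The choice
$\mu=\min(\mu_0,\jbr t^{-\eps/(1+|s|)})$ gives \eqref{eq:growth}.

Now let $s_2>0$ and $\Lambda=\jbr{D_y}^{s_2}$. Since
$\jbr{\eta_1+\eta_2}^{s_2}\ls\jbr{\eta_1}^{s_2}+\jbr{\eta_2}^{s_2}$, estimate
\eqref{eq:Hbil} implies
\[
 \|\Lambda\partial_x(u_1u_2)\|_{\tilde X}
 \ls\|\Lambda u_1\|_X\|u_2\|_X+\|u_1\|_X\|\Lambda u_2\|_X .
\]
So the iteration in the proof of Lemma~\ref{le:approx} gives
$\|\Lambda u\|_X\ls\|\Lambda f\|_s$, as soon as $\|f\|_s$ is small. By scaling,
regularity in $H^{s_1,s_2}$ persists for a time which depends only on the
$H^{s_1,0}$-norm. By \eqref{eq:growth} it persists for all times. Finally, near
any datum the solution map on $[-T,T]$ is built from finitely many of the local
solution maps of \cite[Theorem 1.2]{Ha}, and these are analytic.
\end{proof}

\end{document}
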